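\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\ee}{\mathbf e}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ret}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\title{Universality and undecidability for algebraic automorphisms}
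\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that no algorithm decides whether a polynomial automorphism of complex
affine space has a periodic point. More precisely, the sets of parameters at
which a family of such automorphisms over $\Q$ has a periodic point are exactly
the computably enumerable unions of constructible sets. The same description
holds for the parameters at which the orbit of one subvariety meets another.
We also disprove the automorphism case of a conjecture of Bell, Satriano, and
Sierra, both on affine space and on a smooth projective threefold.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be an automorphism of a complex quasi-projective variety $X$, and let
$V\subseteq X$ be a closed subvariety. By theorems of Bell \cite{Bell06} and of
Bell, Ghioca, and Tucker \cite{BGT}, the times $n\in\N=\{0,1,2,\ldots\}$ at
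which the orbit of a given point lies in $V$ form an eventually periodic set.
This is the automorphism case of the dynamical Mordell--Lang conjecture. When
$X$ is affine, Bell and Lagarias \cite{BL} proved the same for the times at
which the iterates of a subvariety $Z$ are contained in $V$.

Two extensions from containment to intersection have been proposed, both for
arbitrary endomorphisms. Xie \cite[Question 9.13(i)]{Xie} asked whether the
\emph{return set}
\[
\Ret_f(Z,V)=\{n\in\N:f^n(Z)\cap V\neq\varnothing\}
\]
is eventually periodic when $Z$ and $V$ are irreducible and
$\dim Z+\dim V<\dim X$. Bell, Satriano, and Sierra
\cite[Conjecture 1.2]{BSS} conjectured that
\[
\{n\in\N:\Tor_i^{\cO_X}((f^n)^*\mathcal M,\mathcal N)\neq0\}
\]
is eventually periodic for all coherent sheaves $\mathcal M,\mathcal N$ and all
$i\geq1$. For smooth $X$, they proved this for automorphisms of surfaces and for
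automorphisms that come from an algebraic group action
\cite[Theorem 1.3]{BSS}. Yang and Zhong answered Xie's question affirmatively
for automorphisms of the latter kind on projective varieties
\cite[Theorem 1.13]{YZ}.

Both extensions fail for noninvertible maps. Lee and Nam realized the composite
numbers as a return set; see \cite[Example 1.12]{YZ}. Bell \cite{Bell}
developed their idea to realize every set of the form
\[
B_P=\{n\in\N:P(a_1,\ldots,a_m,n)=0\text{ for some }a_1,\ldots,a_m\in\{0,\ldots,n\}\},
\]
where $P\in\Z[X_1,\ldots,X_m,T]$. He deduced that emptiness of return sets is
undecidable, disproved the conjecture of \cite{BSS} for endomorphisms, and asked
whether it survives for automorphisms. These examples depend on the loss of
information. They recognize that $x$ is an integer by multiplying a coordinate by
$x-1$, $x-2,\ldots$ until it is erased, which an automorphism cannot do.

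We show that automorphisms are nevertheless universal, and that this can be seen
from their periodic points, without choosing any subvarieties. Call a subset of
$\C^m$ \emph{enumerable} if it is the union of a sequence of constructible sets
defined over $\Q$ whose equations and inequations are listed by an algorithm.
For example, the primes, the rational numbers, the totally real numbers, and
$\overline\Q$ are enumerable subsets of $\C$. By a \emph{family of polynomial
automorphisms over $\Q$} we mean an automorphism of $\A^m_\Q\times\A^n_\Q$ of the
form $(x,y)\mapsto(x,f_x(y))$. Periodic points and intersections are always
taken over $\C$. Our main result is an analogue for algebraic dynamics of the
Davis--Putnam--Robinson--Matiyasevich theorem.

\begin{theorem}\label{thm:main}
Let $m\geq1$. For $S\subseteq\C^m$ the following are equivalent.
\begin{enumerate}
\item There is a family $(f_x)$ of polynomial automorphisms over $\Q$ with
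\[
S=\{x\in\C^m:f_x\text{ has a periodic point}\}.
\]
\item There are an automorphism $f$ of an affine space, a closed subvariety $Z$,
and an algebraic family $(V_x)_{x\in\C^m}$ of closed subsets, all defined over
$\Q$, with
\[
S=\{x\in\C^m:\Ret_f(Z,V_x)\neq\varnothing\}.
\]
\item The set $S$ is enumerable.
\end{enumerate}
The dimension in \textup{(1)}, and the pair $(f,Z)$ in \textup{(2)}, can be
chosen to depend only on $m$. The $V_x$ can be chosen to be parallel affine
linear subspaces.
\end{theorem}

The implications towards (3) hold for arbitrary polynomial maps, so nothing is
gained by dropping invertibility. Undecidability needs only a small part of the
proof, and comes with explicit dimensions.

\begin{theorem}\label{thm:undec}
There is a one-parameter family $(f_a)$ of polynomial automorphisms of
$\A^{136}$ over $\Q$ for which no algorithm decides, given $a\in\N$, whether
$f_a$ has a periodic point. There are also a fixed automorphism $f$ of
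$\A^{274}_\Q$ and a fixed closed subvariety $Z\simeq\A^{137}$ for which no
algorithm decides, given an affine linear subspace $V$ of dimension $136$ over
$\Q$, whether $\Ret_f(Z,V)$ is empty.
\end{theorem}

In contrast, it is decidable whether a \emph{given} algebraic point is periodic
\cite[Theorem 1.4]{Whang}, and whether a system of algebraic difference equations
has a solution in complex sequences \cite{OPS}. Apart from \cite{Bell}, the
closest undecidability results are those of Poonen \cite{Poonen}, where one
searches through the whole automorphism group of a variety, and of Pogudin,
Scanlon, and Wibmer \cite{PSW}, where implicit difference equations simulate
piecewise polynomial maps. Here we have a single invertible polynomial map, with
no branching and no ordering on the field. Theorem~\ref{thm:main} is in the
spirit of the theorems of Denef \cite{Denef} and Demeyer \cite{Demeyer} that
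computably enumerable sets of polynomials are Diophantine. Their unknowns range
over polynomials, whereas ours are finitely many complex numbers.

Our substitute for erasure is the Gauss sum. The mean of a quadratic phase built
from a primitive $d$th root of unity is either zero or of absolute value
$d^{-1/2}$, and so the order of a root of unity can be turned into a coordinate.
A refinement of this idea controls the return times exactly, and shows that all
the sets $B_P$ already arise from automorphisms.

\begin{theorem}\label{thm:return}
Let $m\geq1$. There are an affine space $X$, an automorphism $f$ of $X$, and a
closed subvariety $Z$, all defined over $\Q$, with the following property. For
each $P\in\Z[X_1,\ldots,X_m,T]$ there is a closed subvariety $V_P$ over $\Q$ with
\[
\Ret_f(Z,V_P)=\{n\in\N:\Tor_1^{\cO_X}((f^n)^*\cO_{V_P},\cO_Z)\neq0\}=B_P.
\]
Both $Z$ and $V_P$ are isomorphic to affine spaces, and
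$\dim Z+\dim V_P<\dim X$.
\end{theorem}

Taking $P=T-X_1^2$ gives the set of squares, so the answer to Bell's question is
negative. One might still hope for eventual periodicity on projective varieties,
or in small dimension. A different construction, based on Ribet sections
\cite{JR,BE}, rules out both.

\begin{theorem}\label{thm:proj}
There are a smooth complex projective threefold $X$, an automorphism $f$ of $X$,
and a smooth elliptic curve $Z\subset X$ such that the following are equivalent
for $n\in\N$:
\begin{enumerate}
\item $f^n(Z)\cap Z=\varnothing$;
\item $\Tor_1^{\cO_X}((f^n)^*\cO_Z,\cO_Z)=0$;
\item $n$ is a product, possibly empty, of distinct primes congruent to $3$
modulo $4$.
\end{enumerate}
In particular, Xie's question has a negative answer, and
\cite[Conjecture 1.2]{BSS} is false, for automorphisms of smooth projective
threefolds.
\end{theorem}

Three is the least possible dimension for automorphisms of smooth varieties. For
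the conjecture this follows from \cite[Theorem 1.3]{BSS}. In Xie's question on a
surface, one of $Z$ and $V$ is a point, and \cite{BGT} applies to $f$ or to
$f^{-1}$.

Section~\ref{sec:towers} introduces the automorphisms that we use. In
Section~\ref{sec:gauss} we recover the integers from their periodic points and
prove Theorem~\ref{thm:undec}. Section~\ref{sec:corr} expresses polynomials of
arbitrary degree through a bounded number of cubic phases, and
Section~\ref{sec:verify} deduces Theorem~\ref{thm:main}.
Theorems~\ref{thm:return} and~\ref{thm:proj} are proved in
Sections~\ref{sec:time} and~\ref{sec:proj}, which do not depend on
Sections~\ref{sec:corr} and~\ref{sec:verify}.

\section{Towers}\label{sec:towers}

We will describe automorphisms by listing recurrences, rather than by writing out
their coordinates. This section explains which recurrences are allowed.

\begin{definition}
A \emph{tower} is an automorphism of an affine space obtained from the identity
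of $\A^0$ by finitely many steps of the following kind. Given $\sigma$ on $\A^n$,
a matrix $M\in\mathrm{SL}_k(\Z[y_1,\ldots,y_n])$, and a vector
$\phi\in\Z[y_1,\ldots,y_n]^k$, pass to the automorphism
\[
(y,s)\longmapsto\bigl(\sigma(y),\,M(y)s+\phi(y)\bigr)
\]
of $\A^{n+k}$.
\end{definition}

Products of towers are towers. A tower and its inverse have integer coefficients
and Jacobian determinant $1$. Moreover, if $\deg\sigma^j=O(j^c)$, then the degrees
after one more step are $O(j^{c+1})$. Thus every tower has first dynamical degree
$1$, as do all the automorphisms of affine space constructed in this paper.

Let $y$ be a periodic point of a tower $\sigma$. For an integer polynomial $\phi$
in the coordinates, we write $\phi_j=\phi(\sigma^j(y))$ for $j\in\Z$. The mean
of a periodic sequence $g$ over a period is denoted by $\av g$ or $\av{g_j}$;
means are always taken over the index $j$. We call $\phi$ a \emph{constant} if it
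takes a single value on each periodic orbit. We call it a \emph{unit} if there is
an integer polynomial, denoted by $1/\phi$, whose product with $\phi$ is $1$ at
every periodic point.

\begin{definition}
A set $S\subseteq\C^m$ is \emph{definable} if there are a tower $\sigma$ and
constants $\pi_1,\ldots,\pi_m$ such that $S$ is the image of the set of periodic
points of $\sigma$ under $(\pi_1,\ldots,\pi_m)$.
\end{definition}

\begin{lemma}\label{lem:tools}
Let $\sigma$ be a tower, $\phi$ an integer polynomial, and $\lambda$ a unit. By
extending $\sigma$ to a larger tower, and ignoring some auxiliary coordinates,
one can modify its set of periodic points in any of the following ways.
\begin{enumerate}
\item[(a)] Adjoin a constant with an arbitrary value.
\item[(b)] Adjoin a constant equal to $\av\phi$.
\item[(c)] Keep only the points where given constants satisfy a given polynomial
equation over $\Z$, or lie in a given definable set. Alternatively, keep only the
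points where a given constant is nonzero, and make that constant a unit.
\item[(d)] Adjoin an arbitrary periodic solution $s$ of
$s_{j+1}=\lambda_js_j+\phi_j$.
\item[(e)] Adjoin, as a unit, an arbitrary nonzero periodic solution $s$ of
$s_{j+1}=\lambda_js_j$.
\end{enumerate}
In \textup{(d)} and \textup{(e)} the solution may have any period, and points
that admit no solution are discarded.
\end{lemma}

\begin{proof}
Periodic points of an extension project to periodic points of $\sigma$, so
constants remain constants and units remain units.

For (a), adjoin a coordinate $c\mapsto c$. For (b), adjoin in addition
$s\mapsto s+\phi-c$. A point lying over a periodic point of $\sigma$ is then
periodic exactly when $c=\av\phi$.

For (c), an equation $g=0$ among constants is imposed by adjoining
$s\mapsto s+g$. To impose membership in a definable set, take the product with a
tower that defines the set, and equate the two lists of constants. To impose
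$c\neq0$, adjoin a constant $c'$ and the equation $cc'=1$.

For (d), put $\lambda'=1/\lambda$ and use the matrix from Whitehead's lemma,
\begin{equation}\label{eq:W}
W(\lambda,\lambda')=
\begin{pmatrix}\lambda(2-\lambda\lambda')&\lambda\lambda'-1\\
1-\lambda\lambda'&\lambda'\end{pmatrix}.
\end{equation}
Its determinant is identically $1$, and it equals
$\operatorname{diag}(\lambda,\lambda')$ wherever $\lambda\lambda'=1$. Extend
$\sigma$ by two coordinates $(s,s')$, using this matrix and the vector
$(\phi,0)$. Over a periodic orbit of $\sigma$ we get
\[
s_{j+1}=\lambda_js_j+\phi_j,\qquad s'_{j+1}=s'_j/\lambda_j,
\]
and the second recurrence always has the periodic solution $s'=0$. For (e), take
$\phi=0$. Then $ss'$ is a constant, and we impose $ss'=1$. Every nonzero periodic
$s$ survives, with $s'_j=1/s_j$.
\end{proof}

In particular, definable sets are closed under products, finite intersections,
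and images and preimages under integer polynomial maps. From now on we use the
lemma without comment.

\section{Counting without a counter}\label{sec:gauss}

The construction of Lee and Nam gets its integers from a counter $t\mapsto t+1$,
but a map with a counter has no periodic points. We get ours from the classical
computation of the absolute value of a Gauss sum. Write $\mu_n$ for the group of
$n$th roots of unity.

\begin{lemma}[The Gauss tower]\label{lem:gauss}
There is a tower on $\A^{15}$, with constants $q,d$ and units $a,w$, such that at
every periodic point
\begin{enumerate}
\item $d$ is a positive integer and $q$ is a primitive $d$th root of unity;
\item $a_j=a_0q^j\in\mu_{2d}$ for all $j$;
\item $w_{j+d}=w_j$ for all $j$, and $\av{w_{j+h}/w_j}=0$ whenever $d\nmid h$.
\end{enumerate}
Every root of unity is the value of $q$ at some periodic point.
\end{lemma}

\begin{proof}
Adjoin a constant unit $q$, units $a$ and $w$, and a constant $d$, subject to
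\[
a_{j+1}=qa_j,\qquad w_{j+1}=a_jw_j,\qquad d\,\av{w}\av{1/w}=1.
\]
Each of $q,a,w$ uses three coordinates, each of the two means uses two, and $d$
with the last equation uses two more, for a total of $15$.

At a periodic point, $q$ is a root of unity because $a$ is periodic and nonzero.
Let $\ell$ be its order. We have
\[
w_{j+h}/w_j=a_0^hq^{\binom h2}\cdot q^{hj}.
\]
This has mean zero if $\ell\nmid h$. For $h=\ell$ it gives $w_{j+\ell}=\chi w_j$
with $\chi=a_0^\ell q^{\binom\ell2}$. Since $\av w\neq0$, we must have $\chi=1$.
Hence $a_0^{2\ell}=1$, and
\begin{equation}\label{eq:gauss}
\av w\av{1/w}=\frac1\ell\sum_{h=0}^{\ell-1}\av{w_{j+h}/w_j}=\frac1\ell.
\end{equation}
Thus $d=\ell$. Conversely, given $q$ of order $\ell$, take $w_0=1$ and choose
$a_0$ so that $\chi=1$. Then $a$ and $w$ are periodic and \eqref{eq:gauss} holds,
so we obtain a periodic point with $d=\ell$.
\end{proof}

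\begin{proof}[Proof of Theorem~\ref{thm:undec}]
By the nine unknowns theorem of Matiyasevich (see Jones \cite{Jones}), there is
$U\in\Z[A,X_1,\ldots,X_9]$ for which the set
\[
H=\{a\in\N:U(a,u)=0\text{ for some }u\in\N^9\}
\]
is undecidable. Let $\sigma$ be the product of nine Gauss towers, with constants
$d_1,\ldots,d_9$, and define $f_a$ on $\A^{135}\times\A^1$ by
\[
f_a(y,s)=\bigl(\sigma(y),\,s+U(a,d_1-1,\ldots,d_9-1)\bigr).
\]
By Lemma~\ref{lem:gauss}, for $a\in\N$ this map has a periodic point if and only
if $a\in H$.

Now let $\tau(a,y,s)=(a,f_a(y,s))$ on $\A^{137}$. Put $f=\mathrm{id}\times\tau$,
let $Z$ be the graph of $\tau$, and let $V_a=\{(v,v):v_1=a\}$. Then $f^n(Z)$ is
the graph of $\tau^{n+1}$, so it meets $V_a$ exactly when $f_a^{n+1}$ has a fixed
point.
\end{proof}

\begin{remark}
The skew Laurent ring $\C[y_1,\ldots,y_{136}][t^{\pm1};f_a]$ has a nonzero
finite-dimensional module if and only if $f_a$ has a periodic point. Indeed, the
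support of such a module in $\A^{136}$ is finite and invariant, and conversely the
functions on a finite orbit form such a module. So the existence of a
finite-dimensional representation is undecidable for these noetherian domains.
\end{remark}

The Gauss tower also gives exponentiation with a complex base.

\begin{proposition}\label{prop:exp}
Every computably enumerable subset of $\Z^k$ is definable, and so is
$\{(n,z,z^n):n\in\Z,\ z\in\C^\times\}$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:gauss} shows that $\N$, and hence $\Z$, is definable. By the
Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, a computably enumerable
subset of $\Z^k$ is a projection of the set of integer zeros of an integer
polynomial. This proves the first assertion.

For the second, adjoin to the Gauss tower a constant unit $z$ and a periodic
solution of $s_j-zs_{j+1}=w_j$. Iterating this recurrence gives
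\[
s_j-z^ds_{j+d}=\sum_{h=0}^{d-1}z^hw_{j+h}.
\]
Divide by $w_j=w_{j+d}$ and take means. By Lemma~\ref{lem:gauss}(3), the result is
$(1-z^d)\av{s/w}=1$. In particular $z^d\neq1$. Conversely, if $z^d\neq1$, then
$s_j=(1-z^d)^{-1}\sum_{h=0}^{d-1}z^hw_{j+h}$ is a periodic solution. Adjoining a
constant $y$ with $(1-y)\av{s/w}=1$, we see that
\[
\mathcal E=\{(d,z,z^d):d\in\Z_{\geq1},\ z\in\C^\times,\ z^d\neq1\}
\]
is definable. For $d\geq1$ and any $z\neq0$, we have $y=z^d$ if and only if there
are $c,y'$ such that $(d,c,y')$ and $(d,cz,yy')$ lie in $\mathcal E$; for one
direction take $|c|$ large. Finally, $z^n=z^{d}/z^{d'}$ whenever $n=d-d'$.
\end{proof}

\section{Every polynomial is a correlation}\label{sec:corr}

Theorem~\ref{thm:main} asks for much more than the integers. A single tower has
to evaluate polynomials of every degree at arbitrary complex points, although it
has no room to store their coefficients. We will hide the coefficients in the
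correlations of a bounded number of periodic sequences.

Write $\ee(t)=\exp(2\pi it)$. A \emph{cubic phase} is a sequence $\ee(F(j)/M)$,
where $F\in\Z[J]$ has degree at most $3$ and $M$ is a product of distinct primes
greater than $3$. For finitely many distinct primes $p$ and polynomials
$F_p\in\Z[J]$, the Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
\Bigl\langle\ee\Bigl(\sum_pF_p(j)/p\Bigr)\Bigr\rangle
=\prod_p\av{\ee(F_p(j)/p)}.
\end{equation}

Fix $m\geq1$ and put $r=2\cdot3^{m+4}-1$. In this section and the next, we attach
to $x\in(\C^\times)^m$ the numbers
\begin{equation}\label{eq:z}
z_i=2x_i\quad(1\leq i\leq m),\qquad z_i=2\quad(m<i\leq r).
\end{equation}
The factors $2$ will later keep products of the $z_i$ away from roots of unity.
The point of the next result is that $r$ does not depend on $P$.

\begin{proposition}\label{prop:corr}
Let $P\in\Z[X_1,\ldots,X_m]$ have nonnegative coefficients. There are cubic phases
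$w^{(1)},\ldots,w^{(r)}$ and integers $\alpha_i<\beta_i$ such that, for all
$x\in(\C^\times)^m$,
\begin{equation}\label{eq:corr}
P(x)=\Bigl\langle\,\prod_{i=1}^r\ \sum_{\alpha_i\leq h<\beta_i}
z_i^h\,w^{(i)}_{j+h}\Bigr\rangle.
\end{equation}
\end{proposition}

\begin{proof}
Put $k=m+4$. All intervals below are intervals of integers.

\smallskip
\emph{Step 1: two quadratic equations.} We use G\"odel's method of coding a
finite sequence by remainders. Write $P=\sum_\nu P_\nu X^\nu$ with
$\nu\in[0,\delta)^m$, and put $\iota(\nu)=1+\sum_i\nu_i\delta^{i-1}$. Choose a
positive multiple $b$ of $(\delta^m)!$ that exceeds every $P_\nu$. The numbers
$1+\iota(\nu)b$ are pairwise coprime, so there is $c\in\N$ whose remainder modulo
$1+\iota(\nu)b$ is $P_\nu$ for every $\nu$. In the $k$ variables
$u=(\nu_1,\ldots,\nu_m,v_1,\ldots,v_4)$, set
\[
Q_1=v_1(1+\iota(\nu)b)+(1+v_2+v_3)-c,\qquad
Q_2=(1+v_2+v_3)+v_4-\iota(\nu)b.
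\]
These have degree at most $2$. For fixed $\nu\in[0,\delta)^m$ and $v\in\N^4$, the
equations $Q_1=Q_2=0$ say that $1+v_2+v_3$ is the remainder $P_\nu$, and they
determine $v_1$ and $v_4$. So there are exactly $P_\nu$ solutions $v$. Choose
$D\geq\delta$ such that all the solutions lie in
$\Pi=[0,\delta)^m\times[0,D)^4$. Then
\begin{equation}\label{eq:count}
P(x)=\sum_{\substack{u\in\Pi\\Q_1(u)=Q_2(u)=0}}x_1^{u_1}\cdots x_m^{u_m}.
\end{equation}

Let $B=\{-1,0,1\}^k$. For $i=1,2$ there are polynomials $F_{i,t}\in\Z[J]$ of
degree at most $3$, indexed by $t\in B$, such that
\begin{equation}\label{eq:polar}
\sum_{t\in B}F_{i,t}(J+t\cdot u)=12\,J\,Q_i(u).
\end{equation}
This follows, one monomial of $Q_i$ at a time, from the identities
\[
(J+v)^2-(J-v)^2=4Jv,\qquad (J+v)^3+(J-v)^3-2J^3=6Jv^2,
\]
and $2u_au_{a'}=(u_a+u_{a'})^2-u_a^2-u_{a'}^2$.

\smallskip
\emph{Step 2: the intervals.} Put $T=2kD+1$ and $\Omega=B\cup TB$. This set has
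$r$ elements, and we use it in place of $\{1,\ldots,r\}$, with the standard basis
vector $\epsilon_i$ corresponding to $i$ for $i\leq m$. Define intervals $I_t$
for $t\in\Omega$ as follows. Let $I_0=\{0\}$, let $I_{\epsilon_a}$ be the $a$th
side of $\Pi$ for $1\leq a\leq k$, and let $I_t=[-kDT,kDT]$ for every other $t$.
Put $I=\prod_{t}I_t\subset\Z^\Omega$.

Let $\mathcal Q\subseteq\Q^\Omega$ be the space of restrictions to $\Omega$ of
rational polynomials of degree at most $2$ on $\Q^k$. We claim that
\begin{equation}\label{eq:linear}
I\cap\mathcal Q=\{(t\cdot u)_{t\in\Omega}:u\in\Pi\}.
\end{equation}
The right side is clearly contained in the left. Conversely, let
$h\in I\cap\mathcal Q$. Since $h_0=0$, we can write $h_t=t\cdot u+G(t)$ with $G$
a quadratic form. For $t\in B$, the number $2G(t)=h_t+h_{-t}$ is an integer, and
\[
T^2\,|2G(t)|=|h_{Tt}+h_{-Tt}|\leq2kDT<T^2.
\]
Hence $G$ vanishes on $B$, and so $G=0$. Now $u_a=h_{\epsilon_a}$ for all $a$,
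whence $u\in\Pi$. This proves the claim.

\smallskip
\emph{Step 3: the phases.} Let $\gamma_1,\ldots,\gamma_L\in\Z^\Omega$ be a basis
of the orthogonal complement of $\mathcal Q$. Choose distinct primes
$p_1,\ldots,p_L,p'_1,p'_2$ that are greater than $3$, than every
$|2\gamma_l\cdot h|$ with $h\in I$, and than every $|12Q_i(u)|$ with $u\in\Pi$.
Put $F_{i,t}=0$ for $t\notin B$, and define cubic phases
\[
w^{(t)}_j=\ee\Bigl(\sum_{l=1}^L\frac{\gamma_{l,t}\,j^2}{p_l}
+\frac{F_{1,t}(j)}{p'_1}+\frac{F_{2,t}(j)}{p'_2}\Bigr).
\]
With these phases and the intervals $I_t$, the right side of \eqref{eq:corr} is
\[
\sum_{h\in I}C(h)\prod_tz_t^{h_t},\qquad\text{where}\quad
C(h)=\Bigl\langle\prod_tw^{(t)}_{j+h_t}\Bigr\rangle.
\]
By \eqref{eq:crt}, $C(h)$ is a product with one factor for each prime. The
constant functions lie in $\mathcal Q$, so $\sum_t\gamma_{l,t}=0$, and the factor
at $p_l$ is
\[
\ee\Bigl(\sum_t\gamma_{l,t}h_t^2/p_l\Bigr)\,
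\bigl\langle\ee\bigl(2(\gamma_l\cdot h)j/p_l\bigr)\bigr\rangle.
\]
It vanishes unless $\gamma_l\cdot h=0$. Thus $C(h)=0$ unless $h\in\mathcal Q$,
which by \eqref{eq:linear} means that $h_t=t\cdot u$ for some $u\in\Pi$.

For such an $h$, the function $t\mapsto h_t^2$ also lies in $\mathcal Q$, so the
factor at each $p_l$ is exactly $1$. By \eqref{eq:polar}, the factor at $p'_i$ is
$1$ if $Q_i(u)=0$ and is $0$ otherwise. Finally, $\sum_th_t=0$ because
$\Omega=-\Omega$, and so $\prod_tz_t^{h_t}=x_1^{u_1}\cdots x_m^{u_m}$. The
proposition now follows from \eqref{eq:count}.
\end{proof}

\section{Trust, but verify}\label{sec:verify}

A tower can generate cubic phases, but we have not said how it should select the
ones that belong to a given polynomial. We let it guess them, and then test the
guess at one well-chosen integer point. Identifying a polynomial of bounded
complexity by a single value is a familiar device in Diophantine definitions;
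compare \cite{Denef}. For the test to be conclusive, the tower must first certify
that its guess comes from a known finite list.

\begin{lemma}\label{lem:certify}
There is a tower with a constant $N$ and a unit $w$ such that the following hold.
\begin{enumerate}
\item At every periodic point, $N$ is a positive integer and, with $K=96N$, we
have $w_j\in\mu_K$ and $w_{j+K}=w_j$ for all $j$.
\item For every cubic phase there is $N_0\geq1$ such that the phase occurs as $w$
at a periodic point, with $N$ equal to any given positive multiple of $N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using Proposition~\ref{prop:exp}, adjoin a positive integer $N$ and a constant
unit $u^{(0)}\in\mu_N$. Then adjoin units $u^{(1)},\ldots,u^{(4)}$ with
\[
u^{(k)}_{j+1}=u^{(k-1)}_ju^{(k)}_j,
\]
and put $w=u^{(3)}$. For $k=1,2,3$, adjoin a copy of the Gauss tower, whose $q$
and $a$ we denote by $q_k$ and $a^{(k)}$. Adjoin the means
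\[
A_k=\av{u^{(k)}a^{(k)}},\qquad A'_k=\av{1/(u^{(k)}a^{(k)})},
\]
and impose the conditions
\begin{equation}\label{eq:test}
q_k^N=1,\qquad A_kA'_k\neq0,\qquad (A_k/A'_k)^N=1.
\end{equation}

To prove (1), we show by induction that $u^{(k)}$ takes values in
$\mu_{2^{k+1}N}$ for $k\leq3$. This holds for $k=0$. Let $1\leq k\leq3$, and put
$L=2^kN$ and $\eta=u^{(k)}_0$. By the inductive hypothesis, $u^{(k)}$ takes values
in $\eta\mu_L$. Its product over a period of $u^{(k+1)}$ is $1$, so $\eta$ is a
root of unity. By Lemma~\ref{lem:gauss}(2), $a^{(k)}$ takes values in
$\mu_{2N}\subseteq\mu_L$. Hence $A_k\in\eta\,\Q(\mu_L)$ and
$A'_k\in\eta^{-1}\Q(\mu_L)$, and \eqref{eq:test} gives $\eta^2\in\Q(\mu_L)$. As
$L$ is even, the roots of unity in this field are the elements of $\mu_L$.
Therefore $\eta\in\mu_{2L}$, which completes the induction.

So $u^{(0)},\ldots,u^{(3)}$ take values in $\mu_{16N}$. We have
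\[
w_{j+K}=w_j\,(u^{(2)}_j)^{K}(u^{(1)}_j)^{\binom K2}(u^{(0)})^{\binom K3},
\]
and the three exponents are divisible by $16N$. This proves (1).

For (2), we first observe that if the mean $A$ of a cubic phase is nonzero, then
$A/\overline A$ is a root of unity. By \eqref{eq:crt}, it is enough to check this
for $\ee(F(j)/p)$ with $p>3$ prime. If $F$ has degree $3$ modulo $p$, then after a
translation of $j$ it is a constant plus an odd polynomial, so $A$ is a root of
unity times a real number. If $F$ has degree $2$, then $pA$ is a root of unity
times a quadratic Gauss sum, whose square is $\pm p$. In smaller degree, $A$ is
zero or a root of unity. This proves the observation.

Now let $w_j=\ee(F(j)/M)$ be a cubic phase. For $k\leq3$ put
$u^{(k)}_j=\ee(\Delta^{3-k}F(j)/M)$, where $\Delta$ is the forward difference
operator, and put $u^{(4)}_0=1$. All five sequences are $M^2$-periodic. For
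$k=1,2,3$, the $M$-periodic sequence $u^{(k)}$ has a nonzero Fourier coefficient,
so we can choose $q_k\in\mu_M$ with $\av{u^{(k)}_jq_k^j}\neq0$. Take a periodic
point of the Gauss tower with $q=q_k$. Then $A_k$ is the root of unity
$a^{(k)}_0$ times the nonzero mean of a cubic phase, and $A'_k=\overline{A_k}$.
Hence $u^{(0)}$, the $q_k$, and the ratios $A_k/A'_k$ are roots of unity. Let
$N_0$ be a common multiple of their orders.
\end{proof}

Fix a computable listing $P_0,P_1,\ldots$ of $\Z[X_1,\ldots,X_m]$.

\begin{proposition}[The universal tower]\label{prop:univ}
The set $\cU=\{(e,x,P_e(x)):e\in\N,\ x\in\C^m\}$ is definable.
\end{proposition}

\begin{proof}
\emph{Step 1: guessing.} For $N\geq1$ and $K=96N$, a \emph{guess of level $N$} is
a tuple $g=(\alpha_i,\beta_i,v^{(i)},\tilde v^{(i)})_{1\leq i\leq r}$, where
$\alpha_i,\beta_i$ are integers of absolute value at most $N$, and
$v^{(i)},\tilde v^{(i)}$ are $K$-periodic sequences with values in $\mu_K$. There
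are finitely many guesses of each level. With $z_i$ as in \eqref{eq:z}, put
\[
\phi^{(i)}_j=z_i^{\alpha_i}v^{(i)}_j-z_i^{\beta_i}\tilde v^{(i)}_j,\qquad
\hat s^{(i)}_j=\frac1{1-z_i^K}\sum_{h=0}^{K-1}z_i^h\phi^{(i)}_{j+h},\qquad
R_g(x)=\Bigl\langle\prod_{i=1}^r\hat s^{(i)}_j\Bigr\rangle.
\]
Thus $R_g$ is a rational function of $x$ over $\Q(\mu_K)$. When $z_i^K\neq1$, the
sequence $\hat s^{(i)}$ is the unique $K$-periodic solution of
\begin{equation}\label{eq:resolvent}
s^{(i)}_j-z_is^{(i)}_{j+1}=\phi^{(i)}_j.
\end{equation}

Take $2r$ copies of the tower in Lemma~\ref{lem:certify}, require their constants
$N$ to agree, and call their units $v^{(i)}$ and $\tilde v^{(i)}$. Adjoin integers
$e\geq0$ and $\alpha_i,\beta_i\in[-N,N]$. Every periodic point of the resulting
tower carries a guess $g$ of level $N$.

\smallskip
\emph{Step 2: evaluating.} Given a tuple of constants $x$, we extend the tower as
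follows. Using Proposition~\ref{prop:exp}, require that
\begin{equation}\label{eq:nonres}
x_1\cdots x_m\neq0,\qquad \prod_{i\in J}z_i^K\neq1\quad
\text{for every nonempty }J\subseteq\{1,\ldots,r\},
\end{equation}
make the $z_i$ units, and adjoin the constants $z_i^{\alpha_i}$ and
$z_i^{\beta_i}$. Then adjoin periodic solutions $s^{(i)}$ of
\eqref{eq:resolvent}, and the constant $\av{\prod_is^{(i)}}$. Every periodic
point satisfying \eqref{eq:nonres} survives, since we may take
$s^{(i)}=\hat s^{(i)}$.

We claim that the new constant always equals $R_g(x)$. Any periodic solution of
\eqref{eq:resolvent} has the form $s^{(i)}_j=\hat s^{(i)}_j+c_iz_i^{-j}$, with
both summands periodic. Expand the product $\prod_is^{(i)}_j$. The term that uses
the second summand exactly for $i\in J$ is multiplied by
$\prod_{i\in J}z_i^{-K}$ when $j$ is increased by $K$. By \eqref{eq:nonres}, its
mean is zero unless $J$ is empty. This proves the claim.

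\smallskip
\emph{Step 3: verifying.} Condition \eqref{eq:nonres} holds whenever all
$|x_i|\geq1$. Let $\xi(e,N)$ be the first point $\xi$, in a fixed computable
listing of $\Z_{\geq1}^m$, such that $R_g(\xi)\neq P_e(\xi)$ for every guess $g$
of level $N$ with $R_g\neq P_e$. Such a point exists because there are finitely
many guesses and $\Z_{\geq1}^m$ is Zariski dense. It can be computed by exact
arithmetic in $\Q(\mu_K)$. By Proposition~\ref{prop:exp}, we may therefore adjoin
$\xi=\xi(e,N)$ and the integer $P_e(\xi)$ as constants.

Apply Step 2 at $\xi$, and impose $R_g(\xi)=P_e(\xi)$. The periodic points that
remain are those at which $R_g=P_e$ as rational functions. Now adjoin arbitrary
constants $x$, and apply Step 2 again, at $x$ and with the same guess. The triples
$(e,x,R_g(x))$ so obtained form a definable set $\cU_0\subseteq\cU$.

\smallskip
\emph{Step 4: correct guesses exist.} Suppose that $P_e$ has nonnegative
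coefficients, and take $w^{(i)},\alpha_i,\beta_i$ from
Proposition~\ref{prop:corr}. The sequences $v^{(i)}_j=w^{(i)}_{j+\alpha_i}$ and
$\tilde v^{(i)}_j=w^{(i)}_{j+\beta_i}$ are cubic phases. By
Lemma~\ref{lem:certify}(2), the resulting tuple $g$ occurs in Step 1 for a
suitable $N$. The sequence
\[
j\longmapsto\sum_{\alpha_i\leq h<\beta_i}z_i^hw^{(i)}_{j+h}
\]
is a $K$-periodic solution of \eqref{eq:resolvent}, so it equals $\hat s^{(i)}$,
and \eqref{eq:corr} gives $R_g=P_e$. Thus $\cU_0$ contains $(e,x,P_e(x))$ whenever
$P_e$ has nonnegative coefficients and all $|x_i|\geq1$.

It remains to remove these two restrictions. Write $x+c$ for
$(x_1+c,\ldots,x_m+c)$. The identity
\[
P_e(X)=P_{e'}(X+c)-P_{e''}(X+c)
\]
is a decidable, hence definable, condition on $(e,e',e'',c)\in\N^4$. A triple
$(e,x,y)$ lies in $\cU$ if and only if there are $e',e'',c$ satisfying this
identity and $y',y''\in\C$ with
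\[
(e',x+c,y')\in\cU_0,\qquad(e'',x+c,y'')\in\cU_0,\qquad y=y'-y''.
\]
Indeed, for a triple in $\cU$ we take $c$ large and separate the positive and
negative coefficients of $P_e(X-c)$. The converse holds because
$\cU_0\subseteq\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $n$, quantifier elimination computes the constructible set of $x$ for
which $f_x^{n+1}$ has a fixed point, and likewise the set of $x$ for which
$f^n(Z)$ meets $V_x$. So each of (1) and (2) implies (3).

Next we show that every enumerable set $S\subseteq\C^m$ is definable. By
Kronecker's theorem, a closed subset of $\A^m$ defined over $\Q$ is the zero set
of $m+1$ integer polynomials. These can be found by a search, since equality of
constructible sets is decidable. Hence there is a computably enumerable set
$\Sigma\subseteq\N^{m+2}$ such that $x\in S$ if and only if
\[
P_{e_0}(x)\neq0,\qquad P_{e_1}(x)=\cdots=P_{e_{m+1}}(x)=0
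\]
for some $(e_0,\ldots,e_{m+1})\in\Sigma$. By Propositions~\ref{prop:exp}
and~\ref{prop:univ}, $S$ is definable.

Let $S_a\subseteq\C^m$ be the enumerable set listed by the $a$th algorithm. The set
\[
\{(a,x):a\in\N,\ x\in S_a\}\subseteq\C^{m+1}
\]
is itself enumerable, and so it is definable. Let $\sigma$ be a tower on $\A^n$
that defines it through a tuple of constants $\pi$. After adjoining new constants
and equating them with $\pi$, we may assume that $\pi$ is a coordinate projection.
These data depend only on $m$. For $S=S_a$, the family
\[
f_x(y,s)=\bigl(\sigma(y),\,s+\pi(y)-(a,x)\bigr)
\]
on $\A^n\times\A^{m+1}$ satisfies (1). For (2), take $f=\mathrm{id}\times\sigma$,
let $Z$ be the graph of $\sigma$, and put $V_x=\{(y,y):\pi(y)=(a,x)\}$.
\end{proof}

\section{Right on time}\label{sec:time}

So far the time of a return has been left free. If it is prescribed to be $d$,
then orders of roots of unity give us only the divisors of $d$, whereas the sets
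$B_P$ call for a whole interval of integers. We obtain the interval by taking
discrete logarithms.

\begin{lemma}\label{lem:log}
There are a tower $\rho$ on an affine space $Y$, two coordinates $x,D$ fixed by
$\rho$, and a closed subset $\Gamma\subseteq Y\times Y$ defined over $\Q$, such
that for every odd $d\geq1$,
\[
\{(x(y),D(y)):(y,\rho^d(y))\in\Gamma\}=\{0,1,\ldots,d-1\}\times\{d\}.
\]
\end{lemma}

\begin{proof}
Subscripts now refer to the orbit of an arbitrary point $y$. Take fixed
coordinates $x,D,G,q$, and coordinates that evolve by
\begin{gather*}
t_{j+1}=t_j+1,\qquad a_{j+1}=qa_j,\qquad w_{j+1}=a_jw_j,\\
b_{j+1}=qb_j,\qquad v_{j+1}=b_jv_j,\qquad T_{j+1}=T_j+Dw_j-G.
\end{gather*}
To realize these in a tower, give each of $q,a,w,b,v$ a companion coordinate and
use the matrices \eqref{eq:W}. We include among the equations of $\Gamma$ that
each of the five is inverse to its companion at time $0$. This then remains true
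at all times, and the displayed recurrences hold. A sum $\sum_{j=0}^{d-1}\phi_j$
can be written as $s_d-s_0$ by adjoining $s\mapsto s+\phi$. We may therefore take
the remaining equations of $\Gamma$ to be
\begin{gather}
t_0=0,\qquad t_d=D,\qquad a_0=a_d=w_0=v_0=v_d=1,\label{eq:c1}\\
G=\sum_jw_j,\qquad G\sum_j1/w_j=D,\qquad T_0=\sum_jt_jw_j,\label{eq:c2}\\
\sum_j(T_j-xG)/v_j=0,\label{eq:c3}
\end{gather}
where the sums are over $0\leq j<d$. As equations in $(y,\rho^d(y))$, these do
not depend on $d$.

Let $d$ be odd. The equations \eqref{eq:c1} say that
\[
t_j=j,\qquad D=d,\qquad q^d=b_0^d=1,\qquad w_j=q^{\binom j2},\qquad v_j=b_0^jw_j.
\]
The order $\ell$ of $q$ is odd, so $w$ is $\ell$-periodic and \eqref{eq:gauss}
applies. The second equation of \eqref{eq:c2} becomes $d^2/\ell=d$, which says
that $q$ is a primitive $d$th root of unity. Hence $b_0=q^k$ for a unique
$k\in\{0,\ldots,d-1\}$, and $v_j=w_{j+k}/w_k$. Every such $k$ arises from a
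solution of \eqref{eq:c1} and \eqref{eq:c2}, with $x$ arbitrary.

For all $j$ we have
\[
G=\sum_{h=0}^{d-1}w_{j+h},\qquad T_j=\sum_{h=0}^{d-1}h\,w_{j+h}.
\]
Indeed, the second formula holds for $j=0$ by \eqref{eq:c2}, and its right side
increases by $dw_j-G$ when $j$ increases by $1$. For $0\leq h<d$, the sum
$\sum_jw_{j+h}/w_{j+k}$ is $d$ if $h=k$ and is zero otherwise. Therefore
\[
\sum_j\frac{T_j-xG}{v_j}
=w_k\sum_{h=0}^{d-1}(h-x)\sum_j\frac{w_{j+h}}{w_{j+k}}=d\,w_k\,(k-x),
\]
and \eqref{eq:c3} says that $x=k$.
\end{proof}

The following standard fact lets us pass from intersections to Tor sheaves.

\begin{lemma}\label{lem:tor}
Let $f$ be an automorphism of a smooth variety $X$, and let $Z,V$ be smooth
irreducible closed subvarieties with $\dim Z+\dim V<\dim X$. Then
$\Tor_1^{\cO_X}((f^n)^*\cO_V,\cO_Z)\neq0$ if and only if $n\in\Ret_f(Z,V)$.
\end{lemma}

\begin{proof}
Replacing $V$ by $f^{-n}(V)$, we may assume that $n=0$. The Tor sheaf is supported
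on $Z\cap V$. At a point $p\in Z\cap V$, the ideal of $V$ is generated by a
regular sequence of length $\dim X-\dim V>\dim Z$, and the stalk of $\Tor_1$ is
the first Koszul homology of this sequence on $\cO_{Z,p}$. If it vanished, the
sequence would be regular on $\cO_{Z,p}$ by \cite[Theorem 16.5]{Matsumura}. This
is impossible, since its length exceeds $\dim Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
Let $\tau$, acting on $\A^M$, be the product of $2m$ copies of $\rho$ and the
identity on one more coordinate $\nu$. Denote the $x$-coordinates of the copies by
$x_1,x'_1,\ldots,x_m,x'_m$. Let $g=(g_1,\ldots,g_L)$ be a list of polynomials on
$\A^M\times\A^M$ that consists of equations for the $2m$ copies of $\Gamma$,
together with the following polynomials on the first factor:
\[
D-2\nu-1,\qquad x_i+x'_i-\nu\quad(1\leq i\leq m),\qquad P(x_1,\ldots,x_m,\nu).
\]
Here $D$ belongs to the first copy. By adding zero polynomials we arrange that
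$L>M$, with $L$ depending only on $m$. By Lemma~\ref{lem:log}, the equation
$g(y,\tau^{2n+1}(y))=0$ has a solution if and only if there are
$x_i,x'_i\in\{0,\ldots,2n\}$ with $x_i+x'_i=n$ and $P(x_1,\ldots,x_m,n)=0$. This
says exactly that $n\in B_P$.

On $X=\A^M\times\A^M\times\A^L$, put $f(y,y',z)=(y,\tau^2(y'),z)$ and
\[
Z=\{(y,\tau(y),0)\}\simeq\A^M,\qquad V_P=\{(y,y',g(y,y'))\}\simeq\A^{2M}.
\]
Then $f^n(Z)=\{(y,\tau^{2n+1}(y),0)\}$, so $\Ret_f(Z,V_P)=B_P$. Since $3M<2M+L$,
Lemma~\ref{lem:tor} completes the proof.
\end{proof}

\section{A counterexample on a projective threefold}\label{sec:proj}

The preceding constructions add up regular functions along orbits, and on a
projective variety there are no nonconstant functions to add. We use the Weil
pairing instead. Over an elliptic curve with complex multiplication, the
Poincar\'e torsor is a family of semiabelian surfaces carrying special sections,
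which go back to Jacquinot and Ribet \cite{JR}. Bertrand used these \emph{Ribet
sections} to disprove the relative Manin--Mumford conjecture for semiabelian
schemes, and their multiples over torsion points are given by a Weil pairing
\cite[Proposition 3.3]{BE}. Our automorphism is translation by such a section,
after compactifying the fibres and blowing up one point. We give a direct analytic
description, so none of this theory is needed.

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Let $\Lambda=\Z[i]$ and $E=\C/\Lambda$. Consider the Hermitian form
\[
H\bigl((x,y),(x',y')\bigr)=2i\,(x\overline{y'}-y\overline{x'})
\]
on $\C^2$. Its imaginary part takes even integer values on $\Lambda^2$.
Consequently the Appell--Humbert factors
\[
e_\lambda(v)=\exp\Bigl(\pi H(v,\lambda)+\frac\pi2H(\lambda,\lambda)\Bigr)
\qquad(\lambda\in\Lambda^2,\ v\in\C^2)
\]
satisfy $e_{\lambda+\lambda'}(v)=e_\lambda(v+\lambda')e_{\lambda'}(v)$, and they
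define a line bundle $\mathcal L$ on $E^2$. Let $Y$ be the quotient of
$\C^2\times\PP^1$ by the action
\[
\lambda\cdot(v,t)=(v+\lambda,e_\lambda(v)t).
\]
This is the $\PP^1$-bundle over $E^2$ associated with $\mathcal L\oplus\cO$, and so
it is a smooth projective threefold. Write $[x,y;t]$ for the image of $((x,y),t)$.

The linear map $(x,y)\mapsto(x,x+y)$ preserves both $\Lambda^2$ and $H$. Hence
\[
\tau[x,y;t]=[x,x+y;t]
\]
is a holomorphic, and therefore algebraic, automorphism of $Y$. Since $H$
vanishes identically on $\C\times\{0\}$, the map $x\mapsto[x,0;1]$ descends to a
section of the projection $Y\to E$ given by the first coordinate. Let $C\simeq E$
be its image.

Let $n\geq1$. The curve $\tau^n(C)$ is the section $x\mapsto[x,nx;1]$. It meets
$C$ over $x$ if and only if $\omega=nx$ lies in $\Lambda$ and
$e_{(0,\omega)}(x,0)=1$. Now
\[
e_{(0,\omega)}(x,0)=\exp(2\pi i\,x\overline\omega)=\exp(2\pi i\,|\omega|^2/n).
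\]
Writing $\omega=a+bi$, we obtain a bijection
\begin{equation}\label{eq:conic}
\tau^n(C)\cap C\ \longleftrightarrow\ \{(a,b)\in(\Z/n\Z)^2:a^2+b^2=0\}.
\end{equation}
The zero solution corresponds to $o=[0,0;1]$, which is fixed by $\tau$.

Let $X$ be the blow-up of $Y$ at $o$, let $f$ be the automorphism of $X$ induced by
$\tau$, and let $Z$ be the strict transform of $C$. The tangent lines of $C$ and
$\tau^n(C)$ at $o$ project to the lines spanned by $(1,0)$ and $(1,n)$, so they are
distinct. Thus $Z$ and $f^n(Z)$ do not meet on the exceptional divisor, and they
meet in $X$ exactly when the congruence in \eqref{eq:conic} has a nonzero
solution.

If $p^2\mid n$ for a prime $p$, then $(n/p,0)$ is such a solution. If $p\mid n$
and $p\not\equiv3\pmod4$, choose $c$ with $c^2\equiv-1\pmod p$; then $(n/p,cn/p)$
is such a solution. In the remaining case, $n$ is a product of distinct primes
congruent to $3$ modulo $4$. Each of these divides $a^2+b^2$ only if it divides
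both $a$ and $b$, so there is no nonzero solution. This proves that (1) and (3)
are equivalent for $n\geq1$, and both are false for $n=0$. The equivalence of (1)
and (2) is Lemma~\ref{lem:tor}.

Finally, the integers in (3) form an infinite set of squarefree numbers. Every
infinite arithmetic progression contains a number that is not squarefree, so
neither this set nor its complement is eventually periodic.
\end{proof}

The return set in this example is not eventually periodic, but it is governed by
congruences, and the construction does not encode Diophantine equations over $\Z$.
We do not know whether the existence of a periodic point, or of a return, is
decidable for automorphisms of projective varieties.

\end{document}
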